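\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, enumerate, hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Fol}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\cur}[1]{\llbracket #1 \rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Boundary regularity in the anisotropic Plateau problem]{Failure of boundary regularity in the anisotropic Plateau problem in higher codimension}
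\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral currents which minimize a real analytic elliptic integrand may have no regular boundary point, even if their boundary is real analytic and lies on the boundary of a uniformly convex body. Moreover, a minimizer may have infinite density at every boundary point. The examples exist in every dimension~$m \ge 2$, in high codimension, and are obtained by calibrating the leaves of a foliation of a compact manifold.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Plateau problem is whether its solutions attach smoothly to the prescribed contour. Let~$\Gamma \subset \R^N$ be a smooth, closed, oriented submanifold of dimension~$m - 1$, and let~$T$ have least area among the integral currents with
\begin{equation} \label{bdry}
\partial T = \cur{\Gamma}.
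\end{equation}
If~$\Gamma$ lies on the boundary of a uniformly convex body, then~$T$ is a smooth manifold with boundary near every point of~$\Gamma$. This theorem is due to Allard~\cite{A69, A75} and holds in any codimension.

The convexity assumption was removed for hypersurfaces by Hardt and Simon~\cite{HS79}. In higher codimension boundary singularities can occur, and for a long time it was not known whether a general~$\Gamma$ must contain even one regular point. De Lellis, De Philippis, Hirsch and Massaccesi~\cite{DDHM23} settled this question by proving that the regular points form a dense open subset of~$\Gamma$.

\medskip

This paper deals with the same question when the area is replaced by an anisotropic energy
\begin{equation} \label{energy}
\FF(T) := \int F(\vec T) \, d\|T\|,
\end{equation}
where~$F$ is a positive function of the tangent plane, elliptic in the sense of Almgren.

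For such energies minimizers exist and are smooth on a dense open subset of~$\spt T \setminus \Gamma$, in every codimension (see~\cite{A68} and~\cite[Chapter~5]{F69}). At the boundary there are the~$\varepsilon$-regularity theorems of Hardt~\cite{H77} and of Duzaar and Steffen~\cite{DS02}, which apply once~$T$ is known to be close to a half-plane at some scale. The difficulty is to find a point and a scale where this happens. For the area one relies on the monotonicity formula, which is not available for general integrands~\cite{A74}. In codimension one, flat blow-ups at boundary points have recently been obtained by Novack and Resende~\cite{NR26}. In higher codimension, to our knowledge, the existence of a regular boundary point has remained open, with or without a convex barrier. We refer to~\cite{DR26} for an overview of the anisotropic theory.

There are related results for non-parametric integrals. Kristensen and Mingione~\cite{KM10} proved that almost every boundary point is regular for a large class of strongly convex functionals. In higher codimension, however, energies of the form~\eqref{energy} lead to polyconvex rather than convex functionals. The closest earlier counterexample that we know of is that of Guerra and Tione~\cite{GT26}, who constructed a Lipschitz map from~$\R^2$ to~$\R^6$ that minimizes a smooth strongly polyconvex functional and is not of class~$C^1$.

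\medskip

We answer the question in the negative. Consider for instance the curve
\begin{equation} \label{curve}
\Gamma = \left\{ (e^{i t}, e^{2 i t}) : t \in \R \right\} \subset \C^2 = \R^4,
\end{equation}
which is real analytic and lies on a round sphere. We find a real analytic, even, uniformly polyconvex (hence elliptic) integrand on a larger space~$\R^N \supset \R^4$ for which
\begin{center}
\emph{every solution of the Plateau problem is singular at every point of~$\Gamma$.}
\end{center}
The same holds in any dimension~$m \ge 2$, for every null-cobordant contour whose enclosed~$m$-vector is not simple. Hence neither Allard's theorem nor that of~\cite{DDHM23} extends to elliptic integrands, and in higher codimension flat blow-ups need not exist.

Even the most basic area bound fails along the whole contour. Given any rational~$\gamma \in (m - 1, m]$, we can arrange that one of the minimizers is smooth and embedded away from~$\Gamma$ and satisfies
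\begin{equation} \label{growthintro}
\|T\|(B_R(p)) \simeq R^\gamma \quad \mbox{for all } p \in \Gamma \mbox{ and } R \in (0, 1).
\end{equation}
For~$\gamma < m$, its density is infinite at each boundary point. No exponent outside~$(m - 1, m]$ can occur in~\eqref{growthintro}, as we observe in Section~\ref{optsec}. The dimension~$N$ is produced by a compactness argument, and we do not estimate it.

\medskip

The proof draws on several known ideas. We first choose the surface and then extend an integrand from its Gauss image, as is done in the examples of \v{S}ver\'ak and Yan~\cite{SY00} and of Mooney and Savin~\cite{MS16}. Our extension step is akin to that of Ghomi~\cite{G01} for strictly convex submanifolds. Minimality is checked with a calibration~\cite{HL82}. The duality between closed foliated currents and positive exact forms is a twisted version of that of Sullivan~\cite{S76}. The main new ingredient is Proposition~\ref{folprop}, by which the leaves of a compact foliated manifold can be calibrated by a constant form as soon as the closed foliated currents satisfy an algebraic condition.

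The next section contains the definitions and the precise statements.

\section{Definitions and formal statements} \label{defsec}

Let~$2 \le m < N$. We denote by~$\Lambda_m \R^N$ the Euclidean space of~$m$-vectors and by~$\Lambda^m \R^N$ its dual, whose elements we also regard as constant differential forms. An~$m$-vector is \emph{simple} if it can be written as~$v_1 \wedge \dots \wedge v_m$. In particular,~$0$ is simple. The unit simple~$m$-vectors form the oriented Grassmannian~$\G$, which is a compact connected analytic submanifold of~$\Lambda_m \R^N$.

Given~$c \in \R$, we say that a function~$F : \G \to \R$ is \emph{$c$-supported} at~$\sigma \in \G$ if there is~$L \in \Lambda^m \R^N$ such that
\begin{equation} \label{supp}
F(\sigma) = L(\sigma) \quad \mbox{and} \quad F(\tau) \ge L(\tau) + c |\tau - \sigma|^2 \quad \mbox{for all } \tau \in \G.
\end{equation}
An \emph{integrand} is a positive smooth function on~$\G$. It is \emph{even} if~$F(-\tau) = F(\tau)$, and \emph{uniformly polyconvex} if, for some~$c > 0$, it is~$c$-supported at every point.

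Since~$|\tau - \sigma|^2 = 2 - 2 \langle \sigma, \tau \rangle$, uniform polyconvexity means that~$F - 2c$ is the restriction to~$\G$ of a convex, positively one-homogeneous function on~$\Lambda_m \R^N$. It implies ellipticity in the sense of~\cite[5.1.2]{F69}. Indeed, if~$T_0$ is a flat current oriented by~$\sigma$ and~$\partial T = \partial T_0$, then integrating~\eqref{supp} gives
$$
\FF(T) - \FF(T_0) \ge 2 c \left( \MM(T) - \MM(T_0) \right),
$$
where~$\MM$ is the mass. The area integrand~$F \equiv 1$ is uniformly polyconvex.

\medskip

We follow~\cite{F69} for the theory of currents. In particular, integral currents have compact support. An integral~$m$-current~$T$ is \emph{$F$-minimizing} if~$\FF(T) \le \FF(T')$ for every integral current~$T'$ with~$\partial T' = \partial T$.

Suppose that~$\partial T = Q \cur{\Gamma}$, with~$Q$ a positive integer. We call~$p \in \Gamma$ a \emph{regular boundary point} if, in a neighbourhood of~$p$, the set~$\spt T$ is contained in an embedded~$m$-dimensional submanifold of class~$C^1$, with or without boundary. This includes both the one-sided and the two-sided regular points of~\cite{DDHM23}. A \emph{blow-up} of~$T$ at~$p$ is a weak limit of the images of~$T$ under the maps~$x \mapsto (x - p) / R_j$, along a sequence~$R_j \to 0$ for which the masses are locally equibounded.

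\medskip

Throughout the paper,~$\Reg$ stands for one of the two classes ``$C^\infty$'' and ``real analytic''. By a \emph{contour} of class~$\Reg$ we mean a non-empty, closed, oriented, embedded~$(m - 1)$-dimensional submanifold~$\Gamma \subset \R^n$ of class~$\Reg$ which, as an abstract oriented manifold, bounds a compact oriented manifold. The last requirement is met by all spheres, and it is automatic for~$m \le 4$. The \emph{$m$-vector enclosed by~$\Gamma$} is
$$
A(\Gamma) := \sum_{i_1 < \dots < i_m} \left( \int_\Gamma x_{i_1} \, dx_{i_2} \wedge \dots \wedge dx_{i_m} \right) e_{i_1} \wedge \dots \wedge e_{i_m}.
$$
It equals~$\int \vec T \, d\|T\|$ for every~$T$ satisfying~\eqref{bdry}. Our only further assumption is that
\begin{equation} \label{nonsimple}
A(\Gamma) \mbox{ is not simple}.
\end{equation}
This is an open condition. The curve~\eqref{curve} satisfies it, since it encloses the~$2$-vector~$\pi (e_1 \wedge e_2 + 2 \, e_3 \wedge e_4)$. In Section~\ref{optsec} we exhibit, for each~$m$, an analytic sphere that satisfies~\eqref{nonsimple} and lies on the boundary of a uniformly convex body.

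For~$N > n$ we identify~$\R^n$ with~$\R^n \times \{0\} \subset \R^N$. The principal result is the following.

\begin{theorem} \label{mainthm}
Let~$m \ge 2$ and let~$\Gamma \subset \R^n$ be a contour of class~$\Reg$ that satisfies~\eqref{nonsimple}. Then there are~$N > n$ and an even, uniformly polyconvex integrand~$F$ of class~$\Reg$ on the oriented~$m$-planes of~$\R^N$ with the following properties. For each integer~$Q \ge 1$ there exist~$F$-minimizing currents with boundary~$Q \cur{\Gamma}$ and, for every such current~$T$ and every~$p \in \Gamma$,
\begin{enumerate}[(i)]
\item $p$ is not a regular boundary point of~$T$;
\item no blow-up of~$T$ at~$p$ is invariant under the translations along a line of~$T_p \Gamma$. In particular, no blow-up is a sum of half-planes bounded by~$T_p \Gamma$.
\end{enumerate}
\end{theorem}

We deduce Theorem~\ref{mainthm} from a statement about calibrations. It says that~$\Gamma$ bounds a calibrated current, although no calibrated plane contains a vector tangent to~$\Gamma$.

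\begin{theorem} \label{calthm}
Let~$\Gamma$ be as in Theorem~\ref{mainthm} and let~$\gamma \in (m - 1, m]$ be rational. Then there are~$N > n$, an even, uniformly polyconvex integrand~$F$ of class~$\Reg$, a form~$\omega \in \Lambda^m \R^N$ and an integral current~$T_*$ in~$\R^N$ such that:
\begin{enumerate}[(a)]
\item $F \ge \omega$ on~$\G$, and no plane of the set~$K := \{ \tau \in \G : F(\tau) = \omega(\tau) \}$ contains a non-zero vector of~$\R^n$;
\item $\partial T_* = \cur{\Gamma}$ and~$\vec T_* \in K$ almost everywhere;
\item $\spt T_*$ is a compact topological manifold with boundary~$\Gamma$, and~$T_*$ is given by integration, with multiplicity one, over~$\spt T_* \setminus \Gamma$, which is an embedded submanifold of class~$\Reg$;
\item there is~$C \ge 1$ such that
$$
C^{-1} R^\gamma \le \|T_*\|(B_R(p)) \le C R^\gamma \quad \mbox{for all } p \in \Gamma \mbox{ and } R \in (0, 1).
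$$
\end{enumerate}
\end{theorem}

As we shall see,~$T_*$ is~$F$-minimizing and Theorem~\ref{mainthm} holds with this same integrand.

In the analytic case we use three classical facts. Every closed smooth manifold is diffeomorphic to an analytic submanifold of a Euclidean space~\cite{W36}. Every closed analytic manifold embeds analytically in a Euclidean space~\cite{G58}, so that its analytic functions are dense in each~$C^k$. Finally, let~$V_0 \subset V$ be compact analytic submanifolds of a Euclidean space. By Cartan's Theorems~A and~B~\cite{C57}, the ideal sheaf of~$V_0$ is generated by finitely many analytic functions on~$V$, and every analytic function on~$V_0$ extends analytically to~$V$.

The letters~$c$ and~$C$ denote positive constants whose values may vary.

\medskip

The paper proceeds as follows. In Section~\ref{prelsec} we give conditions under which a submanifold of~$\G$ is the set of calibrated planes of a uniformly polyconvex integrand. Section~\ref{auxsec} contains two lemmata on differential forms along a foliation. They are used in Section~\ref{folsec} to produce such submanifolds from foliations. Theorems~\ref{calthm} and~\ref{mainthm} are proved in Sections~\ref{calsec} and~\ref{mainsec}, respectively. In Section~\ref{optsec} we discuss the hypotheses.

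\section{Preliminaries on polyconvex integrands} \label{prelsec}

We start with two elementary observations. The first is that a non-degenerate minimum is stable.

\begin{lemma} \label{stablem}
Let~$V$ be a closed connected Riemannian manifold, and let~$f \in C^2(V)$ satisfy~$f(x_0) = 0$ and~$f \ge c \dist(\cdot, x_0)^2$. Then there are~$\varepsilon, c' > 0$ with the following property. If~$\| \tilde f - f \|_{C^2} < \varepsilon$, $\dist(x, x_0) < \varepsilon$ and~$\tilde f$ vanishes at~$x$ together with its differential, then~$\tilde f \ge c' \dist(\cdot, x)^2$ on~$V$.
\end{lemma}

\begin{proof}
For small~$\varepsilon$, the Hessian of~$\tilde f$ is uniformly positive definite on a fixed coordinate ball centred at~$x_0$, and there we use Taylor's formula at~$x$. Outside that ball,~$\tilde f$ is bounded below by a positive constant.
\end{proof}

For the second, given~$h \in C^2(\G)$ and~$\sigma \in \G$, set
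$$
L_{h, \sigma}(\xi) := \langle h(\sigma) \sigma + \nabla h(\sigma), \xi \rangle \quad \mbox{for } \xi \in \Lambda_m \R^N,
$$
where~$\nabla$ is the gradient along~$\G$. As~$\sigma$ is orthogonal to~$T_\sigma \G$, the functions~$h$ and~$L_{h, \sigma}|_\G$ agree to first order at~$\sigma$. Hence, by Taylor's formula,
\begin{equation} \label{C2supp}
h \mbox{ is } \left( - C \| h \|_{C^2} \right) \mbox{-supported at every point},
\end{equation}
with~$C$ depending only on~$m$ and~$N$. In particular, uniform polyconvexity is preserved by~$C^2$-small perturbations.

\medskip

Let now~$K \subset \G$ be a compact embedded submanifold of class~$\Reg$, without boundary. We consider the following conditions.
\begin{enumerate}
\item[(K1)] There is~$\omega \in \Lambda^m \R^N$ such that~$\omega > 0$ on~$K$.
\item[(K2)] For each~$\sigma \in K$ there are~$\beta \in \Lambda^m \R^N$ and~$C > 0$ such that
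$$
|\beta(\tau)| \le C |\tau - \sigma|^2 \mbox{ for } \tau \in \G, \qquad \beta(\tau) \ge |\tau - \sigma|^2 \mbox{ for } \tau \in K.
$$
\item[(K3)] Every probability measure on~$K$ with simple barycentre is a Dirac mass.
\end{enumerate}

Assume~(K1), so that~$K$ and~$-K$ are disjoint. There is an even function~$W$ of class~$\Reg$ on~$\G$ such that
$$
c \dist(\tau, K \cup -K)^2 \le W(\tau) \le C \dist(\tau, K \cup -K)^2.
$$
Indeed, it suffices to take the even part of the sum of the squares of finitely many generators of the ideal of~$K \cup -K$. Define
$$
F_0 := \sqrt{\omega^2 + W}.
$$
This is a positive even function of class~$\Reg$, and
\begin{equation} \label{F0}
F_0 = \omega \mbox{ on } K, \qquad F_0 - \omega \ge c_0 \dist(\cdot, K)^2 \mbox{ on } \G,
\end{equation}
for some~$c_0 > 0$. Condition~(K2) makes~$F_0$ polyconvex near~$K$.

\begin{proposition} \label{localprop}
Assume~{\rm (K1)} and~{\rm (K2)}. Then there are~$c_1 > 0$ and an open neighbourhood~$U$ of~$K$ in~$\G$ such that~$F_0$ is~$c_1$-supported at every point of~$U$. Moreover, if~$\lambda$ is a finite positive measure on~$K$ and~$\int \tau \, d\lambda(\tau) = t \sigma$ with~$t > 0$ and~$\sigma \in U$, then~$\lambda$ is concentrated at~$\sigma$.
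\end{proposition}

\begin{proof}
Fix~$\sigma \in K$ and let~$\beta$ be as in~(K2). Given~$\tau \in \G$, let~$\tau'$ be a nearest point of~$K$ and set~$d_1 := |\tau - \tau'|$, $d_2 := |\tau' - \sigma|$. The gradient of~$\beta|_\G$ vanishes at~$\sigma$. It is therefore bounded by~$C (d_1 + d_2)$ along a shortest geodesic from~$\tau'$ to~$\tau$, so that
$$
\beta(\tau) \ge d_2^2 - C d_1 (d_1 + d_2).
$$
By~\eqref{F0} and Young's inequality, for small~$\delta > 0$ we get
$$
h(\tau) := F_0(\tau) - \omega(\tau) + \delta \beta(\tau) \ge \frac{c_0}{2} d_1^2 + \frac{\delta}{2} d_2^2 \ge c |\tau - \sigma|^2.
$$
Also~$h(\sigma) = 0$, and thus~$L_{h, \sigma'} \to 0$ as~$\sigma' \to \sigma$. Lemma~\ref{stablem}, applied to~$h - L_{h, \sigma'}$, shows that~$h$ is~$c'$-supported at all points~$\sigma' \in \G$ near~$\sigma$. The same is true of~$F_0$, which differs from~$h$ by a linear function. The first claim now follows from the compactness of~$K$.

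For the second, integrate~\eqref{supp} with respect to~$\lambda$ and use~\eqref{F0}. This gives
$$
t \omega(\sigma) = \int F_0 \, d\lambda \ge t F_0(\sigma) + c_1 \int |\tau - \sigma|^2 \, d\lambda \ge t \omega(\sigma) + c_1 \int |\tau - \sigma|^2 \, d\lambda,
$$
so the last integral vanishes.
\end{proof}

Condition~(K3) allows us to correct~$F_0$ away from~$K$.

\begin{proposition} \label{extprop}
Assume~{\rm (K1)}, {\rm (K2)} and~{\rm (K3)}. Then there is an even, uniformly polyconvex integrand~$F$ of class~$\Reg$ such that~$F \ge \omega$ on~$\G$, with equality exactly on~$K$.
\end{proposition}

\begin{proof}
We first build a Lipschitz function with these properties and then regularize it.

Let~$U$ and~$c_1$ be given by Proposition~\ref{localprop}, and let~$L_\sigma$, for~$\sigma \in U$, be the corresponding linear functions. They form a bounded family, since~$|L_\sigma| \le F_0$ on~$\G$. For~$0 < \varepsilon \le 2 c_1$, the function
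$$
H_1(\xi) := \sup_{\sigma \in U} \left( L_\sigma(\xi) - \varepsilon \langle \sigma, \xi \rangle \right)
$$
is convex and positively one-homogeneous on~$\Lambda_m \R^N$. By~\eqref{supp},
\begin{equation} \label{H1}
H_1 + \varepsilon \le F_0 \mbox{ on } \G, \qquad H_1 + \varepsilon = F_0 \mbox{ on } U.
\end{equation}

Let~$\widehat K$ be the convex cone generated by~$K$. It is closed by~(K1), and~$\widehat K \cap \G = K$ by~(K3). With~$\omega_0 := \min_K \omega > 0$, set
$$
H_2(\xi) := (1 - \delta) \omega(\xi) + \omega_0 \dist(\xi, \widehat K).
$$
This function is also convex and positively one-homogeneous. As~$\G \setminus U$ has positive distance from~$\widehat K$, we can fix~$\delta \in (0, 1/2)$ so small that
\begin{equation} \label{H2a}
H_2 > \omega \quad \mbox{on } \G \setminus U.
\end{equation}
On~$K$ we have~$H_2 \le F_0 - \delta \omega_0$. On~$-K$ we have~$H_2 \le \delta \omega_0$ and~$F_0 \ge \omega_0$. Choosing~$\varepsilon < \delta \omega_0$, we obtain
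\begin{equation} \label{H2b}
H_2 + \varepsilon < F_0 \quad \mbox{on } K \cup -K.
\end{equation}
Consider the seminorm
$$
H(\xi) := \max \left\{ H_1(\xi), H_1(-\xi), H_2(\xi), H_2(-\xi) \right\}.
$$
By~\eqref{H1}--\eqref{H2b}, we have~$H + \varepsilon = F_0$ on an open neighbourhood~$U' \subset \G$ of~$K \cup -K$, and~$H + \varepsilon > |\omega|$ on~$\G \setminus (K \cup -K)$.

Next, let~$(\varphi_j)$ be a smooth non-negative approximate identity on~$SO(N)$ and set
$$
H^{(j)}(\xi) := \int_{SO(N)} H(O \xi) \varphi_j(O) \, dO.
$$
Each~$H^{(j)}$ is a seminorm, and so it is~$0$-supported at every point of~$\G$. It is smooth on~$\G$, because~$SO(N)$ acts transitively there. As~$j \to \infty$, we have~$H^{(j)} \to H$ uniformly on~$\G$ and in~$C^2$ on compact subsets of~$U'$. Take an even function~$\chi \in C^\infty_c(U')$ equal to~$1$ near~$K \cup -K$, and define on~$\G$
$$
F_1 := \varepsilon + H^{(j)} + \chi \, (H - H^{(j)}).
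$$
The constant~$\varepsilon$ is~$(\varepsilon / 2)$-supported, and the last term tends to zero in~$C^2$. By~\eqref{C2supp}, for large~$j$ the smooth even function~$F_1$ is uniformly polyconvex. It equals~$F_0$ near~$K \cup -K$. Since it converges uniformly to~$H + \varepsilon$, for large~$j$ it is also larger than~$|\omega|$ outside~$K \cup -K$.

Consequently,~$u := (F_1^2 - \omega^2) / W$ extends to a smooth, even, positive function on~$\G$, equal to~$1$ near~$K \cup -K$. If~$\tilde u$ is an even polynomial close enough to~$u$ in~$C^2(\G)$, then
$$
F := \sqrt{\omega^2 + \tilde u \, W}
$$
is of class~$\Reg$ and is~$C^2$-close to~$F_1$. By~\eqref{C2supp} again, it has all the required properties.
\end{proof}

\section{Some auxiliary results on foliations} \label{auxsec}

In this section and in the next one,~$M$ is a closed connected manifold and~$\Fol$ is an oriented foliation of~$M$ with leaves of dimension~$m \ge 2$. All differential forms are \emph{leafwise}, that is, they are smooth sections of the exterior powers of~$T^* \Fol$, and~$d$ is the exterior derivative along the leaves. We fix a positive~$m$-form~$\Omega$ and use it to identify~$m$-forms with functions on~$M$.

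A \emph{box} centred at~$x_0$ is a foliated chart with coordinates~$(y, w) \in (-1, 1)^m \times (-1, 1)^{\dim M - m}$ vanishing at~$x_0$. Its plaques are the sets where~$w$ is constant, and~$dy := dy_1 \wedge \dots \wedge dy_m$ is taken to be positive. In a box, the Poincar\'e lemma and its compactly supported version hold with smooth dependence on~$w$.

We also fix a~$1$-form~$\vartheta$ with~$d\vartheta = 0$, and set
$$
D_k \alpha := d\alpha + k \, \vartheta \wedge \alpha, \qquad D := D_1.
$$
In each box there is a smooth function~$s > 0$ with~$\vartheta = d \log s$, and then
\begin{equation} \label{gauge}
D_k \alpha = s^{-k} d (s^k \alpha).
\end{equation}
It follows that~$D_k D_k = 0$. Moreover, for any function~$\psi$ and~$1$-forms~$\zeta_j$ with~$D \zeta_j = 0$,
\begin{equation} \label{leibniz}
D_m (\psi \, \zeta_2 \wedge \dots \wedge \zeta_m) = D\psi \wedge \zeta_2 \wedge \dots \wedge \zeta_m.
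\end{equation}
One should think of~$s$ as a length scale: when~$D \zeta = 0$, the form~$s \zeta$ is locally the differential of a function on the leaf, and this function will be a coordinate in~$\R^N$.

Finally, let~$\eta_1, \dots, \eta_n$ be~$1$-forms with~$D \eta_i = 0$. For~$I = (i_1 < \dots < i_m)$ write~$\eta_I := \eta_{i_1} \wedge \dots \wedge \eta_{i_m}$. We introduce the vector spaces
\begin{align*}
E & := \Big\{ D\psi + \sum_i c_i \eta_i : \psi \in C^\infty(M), \ c_i \in \R \Big\}, \\
\A & := \Big\{ D_m \alpha + \sum_I c_I \eta_I : \alpha \mbox{ an } (m - 1) \mbox{-form}, \ c_I \in \R \Big\}.
\end{align*}
By a \emph{product} we mean a form~$\zeta_1 \wedge \dots \wedge \zeta_m$ with all factors in~$E$.

\begin{lemma} \label{prodlem}
The following statements hold.
\begin{enumerate}[(i)]
\item If the~$(m - 1)$-form~$\alpha$ has compact support in an open set~$V$, then~$D_m \alpha$ is a finite sum of products~$D\psi_1 \wedge \dots \wedge D\psi_m$ with~$\psi_j \in C^\infty_c(V)$.
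\item $\A$ is the set of all finite sums of products.
\item If~$f \in \A$ vanishes near~$x_0$, then~$f$ is a finite sum of products all of whose factors vanish near~$x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), a partition of unity allows us to assume that~$V$ is a box. Let~$\chi \in C^\infty_c(V)$ be equal to~$1$ near~$\spt \alpha$. There the forms~$D(\chi y_j / s) = dy_j / s$ are a coframe. Hence~$\alpha$ is a sum of terms~$\psi_1 \, D\psi_2 \wedge \dots \wedge D\psi_m$ with~$\psi_j \in C^\infty_c(V)$, and we apply~\eqref{leibniz}.

Statement~(ii) follows from~(i) and~\eqref{leibniz}.

We turn to~(iii). In a box centred at~$x_0$ we have~$\eta_i = D h_i$ for some functions~$h_i$, by~\eqref{gauge}. With a suitable cut-off function~$\chi$, the forms~$\eta_i' := \eta_i - D(\chi h_i) \in E$ vanish near~$x_0$. By~\eqref{leibniz}, each difference~$\eta_I - \eta_I'$ is in the range of~$D_m$, so that
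$$
f = D_m \alpha + \sum_I c_I \eta_I'
$$
for some~$\alpha$. In a smaller box we then have~$d(s^m \alpha) = 0$. Since~$m - 1 \ge 1$, we can write there~$\alpha = D_m \alpha'$, for an~$(m - 2)$-form~$\alpha'$. Subtracting~$D_m (\chi' \alpha')$ from~$\alpha$, where~$\chi'$ is another cut-off function, we leave~$D_m \alpha$ unchanged and make~$\alpha$ vanish near~$x_0$. We conclude by using~(i) with~$V = M \setminus \{x_0\}$.
\end{proof}

The next lemma produces non-negative elements of~$\A$ with a prescribed germ at one point.

\begin{lemma} \label{germlem}
Suppose that~$\A$ contains an everywhere positive form~$f_0$. Let~$\phi \ge 0$ be an~$m$-form defined in a neighbourhood~$V$ of~$x_0$, with~$\phi(x_0) = 0$. Then there is~$f \in \A$ such that
$$
f \ge 0 \mbox{ on } M, \qquad f = \phi \mbox{ near } x_0, \qquad \{ f = 0 \} \subset \{ x \in V : \phi(x) = 0 \}.
$$
\end{lemma}

\begin{proof}
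Take a box centred at~$x_0$, contained in~$V$, on which~$\phi \le f_0$. Let~$0 \le \chi \le 1$ be smooth, equal to~$1$ near~$x_0$, and compactly supported in the part of the box where~$y_1 < 1/2$. Let~$\varphi \in C^\infty_c((-1, 1)^m)$ be non-negative, with integral one and support in~$\{ y_1 > 1/2 \}$. Denote by~$b(w) \ge 0$ the integral of the form~$s^m \chi (f_0 - \phi)$ over the plaque with coordinate~$w$, and set
$$
f := (1 - \chi) f_0 + \chi \phi + s^{-m} b(w) \varphi(y) \, dy.
$$
The form~$s^m (f - f_0)$ has compact support in the box and zero integral on each plaque. It is thus equal to~$d\alpha$ for some~$\alpha$ with compact support in the box. Hence~$f = f_0 + D_m (s^{-m} \alpha) \in \A$. The other properties are clear from the definition of~$f$.
\end{proof}

\section{A calibration theorem for foliations} \label{folsec}

We keep the notation of Section~\ref{auxsec}. To a list~$\zeta = (\zeta_1, \dots, \zeta_N)$ of~$1$-forms we associate the map
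$$
P_\zeta : M \to \Lambda_m \R^N, \qquad P_\zeta := \sum_{I} \zeta_I \, e_{i_1} \wedge \dots \wedge e_{i_m}.
$$
The~$m$-vector~$P_\zeta(x)$ is simple. If the linear map~$\zeta(x) : T_x \Fol \to \R^N$ is injective, then~$P_\zeta(x)$ is non-zero and spans the image of~$\zeta(x)$.

We say that a probability measure~$\nu$ on~$M$ is \emph{closed} if
$$
\int_M D_m \alpha \, d\nu = 0 \quad \mbox{for every } (m - 1) \mbox{-form } \alpha.
$$
When~$\vartheta = 0$, these are the foliation cycles of~\cite{S76}.

\begin{proposition} \label{folprop}
Let~$M$, $\Fol$, $\Omega$, $\vartheta$ and~$\eta = (\eta_1, \dots, \eta_n)$ be of class~$\Reg$. Assume that
\begin{equation} \label{hyp}
\int_M P_\eta \, d\nu \mbox{ is not simple, for every closed probability measure } \nu.
\end{equation}
Let~$\psi_1, \psi_2, \dots$ be functions of class~$\Reg$ whose span is dense in~$C^3(M)$, and set
$$
\zeta^{(k)} := (\eta_1, \dots, \eta_n, D\psi_1, \dots, D\psi_k), \qquad P_k := P_{\zeta^{(k)}}.
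$$
Then, for all large~$k$, the forms~$D\psi_1, \dots, D\psi_k$ span~$T_x^* \Fol$ at every~$x \in M$, the map~$\tau_k := P_k / |P_k|$ is an embedding of~$M$ in the oriented Grassmannian of~$\R^{n + k}$, and its image~$K_k$ satisfies~{\rm (K1)}, {\rm (K2)} and~{\rm (K3)}.
\end{proposition}

\begin{proof}
Let~$E_k \subset E$ be the span of the entries of~$\zeta^{(k)}$. The union of these spaces is dense in~$E$ for the~$C^2$ norm. The finite sums of products with factors in~$E_k$ are exactly the functions~$\beta(P_k)$, with~$\beta \in \Lambda^m \R^{n + k}$. The forms~$D\psi$, with~$\psi \in C^\infty(M)$, span~$T^*_x \Fol$ at each point. By density and compactness, so do~$D\psi_1, \dots, D\psi_k$ for large~$k$, and then~$\tau_k$ is well defined.

\smallskip

\emph{Step 1: condition~{\rm (K1)}.} Suppose that~$\A$ contains no everywhere positive function. By the Hahn--Banach theorem, some probability measure~$\nu$ annihilates~$\A$. This measure is closed and~$\int P_\eta \, d\nu = 0$, which contradicts~\eqref{hyp}. Hence there is a positive~$f_0 \in \A$, and Lemma~\ref{germlem} is available. We write~$f_0$ as a sum of products and approximate the factors by elements of~$E_k$. For large~$k$, this gives~$\omega$ with~$\omega(P_k) > 0$ on~$M$.

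\smallskip

\emph{Step 2: condition~{\rm (K2)}.} Fix~$x_0 \in M$, a box centred at~$x_0$, and a cut-off function~$\chi$ supported in the box and equal to~$1$ near~$x_0$. Letting~$t$ run over all the coordinate functions~$y_j$, $w_j$ of the box, set
$$
\phi := \sum_t D\Big( \frac{\chi t y_1}{s} \Big) \wedge D\Big( \frac{\chi t y_2}{s} \Big) \wedge D\Big( \frac{\chi y_3}{s} \Big) \wedge \dots \wedge D\Big( \frac{\chi y_m}{s} \Big) \in \A.
$$
In each term the first two factors vanish at~$x_0$. Since
$$
d(t y_1) \wedge d(t y_2) = t^2 \, dy_1 \wedge dy_2 + t y_1 \, dt \wedge dy_2 + t y_2 \, dy_1 \wedge dt,
$$
formula~\eqref{gauge} gives
$$
\phi = s^{-m} \left( |y|^2 + |w|^2 + y_1^2 + y_2^2 \right) dy \quad \mbox{near } x_0.
$$
Lemma~\ref{germlem} provides~$f \in \A$ that equals~$\phi$ near~$x_0$ and is positive on~$M \setminus \{x_0\}$. Thus~$f \ge c \dist(\cdot, x_0)^2$, for a fixed Riemannian metric on~$M$. Applying Lemma~\ref{prodlem}(iii) to~$f - \phi$, we can write~$f$ as a finite sum
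$$
f = \sum_i \zeta_1^i \wedge \dots \wedge \zeta_m^i, \qquad \mbox{with } \zeta_j^i \in E \mbox{ and } \zeta_1^i(x_0) = \zeta_2^i(x_0) = 0.
$$

Choose~$m$ of the forms~$D\psi_j$ that are a coframe near~$x_0$. Replace each~$\zeta_j^i$ by a~$C^2$-close element~$\tilde\zeta_j^i$ of~$E_k$, with~$k$ large. For~$x$ near~$x_0$, subtract from each of~$\tilde\zeta_1^i$ and~$\tilde\zeta_2^i$ the constant-coefficient combination of the coframe that agrees with it at~$x$. These coefficients are small. The resulting sum of products~$f_x$ is therefore as close to~$f$ in~$C^2$ as we wish, provided the approximation is good enough and~$x$ is close enough to~$x_0$. Each of its terms has two factors vanishing at~$x$, so~$f_x$ vanishes at~$x$ together with its full differential on~$M$. Lemma~\ref{stablem} gives
\begin{equation} \label{fx}
f_x \ge c' \dist(\cdot, x)^2 \quad \mbox{on } M.
\end{equation}
By compactness there is~$k_0$ such that, for every~$x \in M$, a form~$f_x$ with these properties can be built with factors in~$E_{k_0}$. We take~$k_0$ large enough for the previous conclusions to hold as well.

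Let~$k \ge k_0$, $x \in M$ and~$\sigma := \tau_k(x)$. Then~$f_x = \beta(P_k)$, where~$\beta$ is a sum of terms~$\ell_1 \wedge \dots \wedge \ell_m$ in which the covectors~$\ell_1$ and~$\ell_2$ vanish on the plane~$\sigma$. Evaluating such a term on a nearby plane~$\tau$ gives a determinant with two rows of size~$O(|\tau - \sigma|)$. Hence~$|\beta(\tau)| \le C |\tau - \sigma|^2$ on the Grassmannian. Together with~\eqref{fx}, this yields
$$
c \dist(x', x)^2 \le \beta(\tau_k(x')) \le C |\tau_k(x') - \tau_k(x)|^2 \quad \mbox{for all } x' \in M.
$$
Thus~$\tau_k$ is an injective immersion, and so an embedding. Since~$\tau_k$ is Lipschitz, a multiple of~$\beta$ satisfies~(K2).

\smallskip

\emph{Step 3: condition~{\rm (K3)}.} Suppose that~(K3) fails for infinitely many~$k$. For these~$k$ there are probability measures~$\nu_k$ on~$M$, none of which is a Dirac mass, such that~$\int P_k \, d\nu_k$ is simple. Coordinate projections preserve simplicity. Therefore~$\int P_j \, d\nu_k$ is simple for all~$0 \le j \le k$. Along a subsequence,~$\nu_k$ converges weakly to a probability measure~$\nu$, and~$\int P_j \, d\nu$ is simple for every~$j \ge 0$. We claim that~$\nu$ is a Dirac mass.

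Consider the alternating form on~$E$ given by
$$
\B(\zeta_1, \dots, \zeta_m) := \int_M \zeta_1 \wedge \dots \wedge \zeta_m \, d\nu.
$$
It satisfies the Pl\"ucker relation
\begin{equation} \label{plucker}
\begin{aligned}
& \B(\zeta_1, \dots, \zeta_m) \, \B(\zeta_1', \dots, \zeta_m') \\
& \qquad = \sum_{i = 1}^m \B(\zeta_i', \zeta_2, \dots, \zeta_m) \, \B(\zeta_1', \dots, \zeta_{i - 1}', \zeta_1, \zeta_{i + 1}', \dots, \zeta_m').
\end{aligned}
\end{equation}
Indeed, this holds on each~$E_j$ because~$\int P_j \, d\nu$ is simple, and it extends to~$E$ by density.

As~$P_0 = P_\eta$, assumption~\eqref{hyp} shows that~$\nu$ is not closed. Let~$x_0$ be a point in the support of the non-zero functional~$\alpha \mapsto \int D_m \alpha \, d\nu$. Suppose that~$\zeta_1', \dots, \zeta_m' \in E$ vanish on an open neighbourhood~$V$ of~$x_0$. By Lemma~\ref{prodlem}(i), there are~$\zeta_1, \dots, \zeta_m \in E$, supported in~$V$, with~$\B(\zeta_1, \dots, \zeta_m) \ne 0$. Since~$m \ge 2$ and~$\zeta_i' \wedge \zeta_2 = 0$, the right-hand side of~\eqref{plucker} vanishes. Hence~$\B(\zeta_1', \dots, \zeta_m') = 0$. By Lemma~\ref{prodlem}(iii), we deduce that
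$$
\int_M f \, d\nu = 0 \quad \mbox{for every } f \in \A \mbox{ that vanishes near } x_0.
$$
Lemma~\ref{germlem}, with~$\phi = 0$, gives such forms~$f \ge 0$ which are positive outside an arbitrarily small neighbourhood of~$x_0$. Therefore~$\nu$ is the Dirac mass at~$x_0$, as claimed.

It follows that the simple~$m$-vectors~$\int P_{k_0} \, d\nu_k$ converge to~$P_{k_0}(x_0)$. For large~$k$ they are positive multiples of elements of the neighbourhood~$U$ that Proposition~\ref{localprop} associates to~$K_{k_0}$. By the second part of that proposition, the image of the measure~$|P_{k_0}| \nu_k$ under~$\tau_{k_0}$ is concentrated at one point. Since~$\tau_{k_0}$ is injective,~$\nu_k$ is a Dirac mass. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{calthm}} \label{calsec}

We take a manifold bounded by~$\Gamma$ and realize its interior as a leaf of a compact foliated manifold. The foliation is spanned by lifts of the vector fields that vanish on the boundary, which are familiar from asymptotically hyperbolic geometry~\cite{MM87}. To keep these lifts independent over the boundary, we add as a factor the suspension of a hyperbolic toral automorphism.

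\begin{proof}[Proof of Theorem~\ref{calthm}]
Define
\begin{equation} \label{exps}
\kappa := \frac{m - 1}{2 m - 1 - \gamma} \in (0, 1], \qquad \theta := 1 - m (1 - \kappa) = \kappa (\gamma - m + 1) > 0.
\end{equation}
As~$\gamma$ is rational, we can write~$1 - \kappa = a / b$, with integers~$a \ge 0$ and~$b \ge 1$.

\smallskip

\emph{Step 1: a filling of~$\Gamma$.} There are a closed oriented~$m$-dimensional submanifold~$Y$ of some~$\R^l$, a function~$\rho : Y \to \R$ and a map~$g : Y \to \R^n$, all of class~$\Reg$, with the following properties. Zero is a regular value of~$\rho$, the set~$\Sigma := \{ \rho > 0 \}$ is connected, and~$g$ restricts to an orientation-preserving diffeomorphism from~$\partial \Sigma$ onto~$\Gamma$.

In the smooth case, take for~$Y$ the double of a compact oriented manifold bounded by~$\Gamma$, made connected by means of connected sums. In the analytic case, realize this double as an analytic submanifold of~$\R^l$ and replace~$\rho$ by a~$C^1$-close polynomial. This does not change the diffeomorphism type of~$\overline \Sigma$. Then approximate a diffeomorphism from~$\partial \Sigma$ to~$\Gamma$ by a polynomial map, compose it with the nearest point projection onto~$\Gamma$, and extend the result analytically to~$Y$.

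We write~$\vol$ for the Riemannian volume form of~$Y$.

\smallskip

\emph{Step 2: the foliation.} Let~$\mathbb{T}^2 := \R^2 / \Z^2$, and let~$e \in \R^2$ be an eigenvector of the matrix~$J := \left( \begin{smallmatrix} 2 & 1 \\ 1 & 1 \end{smallmatrix} \right)$ with eigenvalue~$\mu > 1$. Let~$S$ be the quotient of~$(\mathbb{T}^2)^l \times (0, +\infty)$ by the group generated by
$$
(q_1, \dots, q_l, h) \longmapsto (J q_1, \dots, J q_l, \mu h).
$$
It is a closed connected analytic manifold. The vector fields
$$
Z_0 := h \, \partial_h, \qquad Z_i := h \, e \cdot \nabla_{q_i} \quad (i = 1, \dots, l)
$$
are invariant under this group. They define pointwise independent vector fields on~$S$. We set
$$
\widehat Y := \left\{ (z, r) \in Y \times \R : \rho(z) = r^{2 b} \right\}, \qquad M := \widehat Y \times S.
$$
Since zero is a regular value of~$\rho$, the set~$\widehat Y$ is a closed connected manifold of class~$\Reg$. It consists of two copies of~$\overline \Sigma$ joined along the boundary.

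At a point of~$M$ lying over~$(z, r)$, we associate to each~$v = (v_1, \dots, v_l) \in T_z Y$ the vector
$$
\hat v := \rho(z) v + \frac{r}{2 b} \, d\rho(v) \, \partial_r + d\rho(v) Z_0 + \sum_{i = 1}^l v_i Z_i.
$$
It annihilates~$\rho - r^{2 b}$, so it is tangent to~$M$. Because of the last term, the linear map~$v \mapsto \hat v$ is injective at every point of~$M$. Its images form an oriented distribution of rank~$m$ and class~$\Reg$. On this distribution we define forms of class~$\Reg$ by
$$
\Omega(\hat v^1, \dots, \hat v^m) := \vol(v^1, \dots, v^m), \qquad \vartheta(\hat v) := \kappa \, d\rho(v), \qquad \eta_i(\hat v) := r^{2 a} dg_i(v).
$$

Every point of~$M$ with~$r \ne 0$ lies in the image of a map~$\iota : \Sigma \to M$ of the form
\begin{equation} \label{leaf}
\iota(z) = \left( z, \, \pm \rho(z)^{1 / (2 b)}, \, \big[ q_1 + t z_1 e, \dots, q_l + t z_l e, \, t \rho(z) \big] \right),
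\end{equation}
with~$q_i \in \mathbb{T}^2$ and~$t > 0$ fixed. Differentiating, we find~$d\iota(\rho v) = \hat v$. Thus~$\iota$ is an integral manifold of the distribution. Since~$r^{2 a} = \rho^{1 - \kappa}$, we also have
\begin{equation} \label{pull}
\iota^* \Omega = \rho^{-m} \vol, \qquad \iota^* \vartheta = d \log \rho^\kappa, \qquad \iota^* \eta_i = \rho^{-\kappa} dg_i.
\end{equation}
The set~$\{ r \ne 0 \}$ is dense in~$M$. By continuity, the distribution is involutive everywhere, and so it defines a foliation~$\Fol$. For the same reason,~\eqref{pull} implies that~$d\vartheta = 0$ and~$D \eta_i = 0$ on the whole of~$M$.

\smallskip

\emph{Step 3: verification of~\eqref{hyp}.} Let~$v$ be a smooth vector field on~$Y$ and let~$\alpha := \Omega(\hat v, \cdot, \dots, \cdot)$. By~\eqref{pull} and~\eqref{exps}, we have~$\rho^{m \kappa} \iota^* \alpha = \vol(\rho^\theta v, \cdot, \dots, \cdot)$. Hence~\eqref{gauge} gives, first where~$r \ne 0$ and then everywhere by continuity,
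$$
D_m \alpha = \left( \rho \dive v + \theta \, d\rho(v) \right) \Omega.
$$
Let~$\nu$ be a closed probability measure on~$M$ and let~$\bar \nu$ be its image under the projection onto~$\overline \Sigma$. Then
\begin{equation} \label{barnu}
\int_{\overline \Sigma} \left( \rho \dive v + \theta \, d\rho(v) \right) d\bar\nu = 0 \quad \mbox{for every } v.
\end{equation}
In~$\Sigma$ the integrand equals~$\rho^{1 - \theta} \dive(\rho^\theta v)$. Using fields with compact support in the connected set~$\Sigma$, we find that
$$
\bar \nu = c_\nu \, \rho^{\theta - 1} \vol \quad \mbox{in } \Sigma,
$$
for a constant~$c_\nu \ge 0$. For an arbitrary~$v$, the contribution of~$\Sigma$ to~\eqref{barnu} is then~$c_\nu \int_\Sigma \dive(\rho^\theta v) \vol$, which vanishes because~$\theta > 0$. Taking~$v = \nabla \rho$, we are left with~$\theta \int_{\partial \Sigma} |\nabla \rho|^2 \, d\bar\nu = 0$. So~$\bar\nu(\partial \Sigma) = 0$, and consequently~$c_\nu > 0$.

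The form~$\eta_I$ is identified with the function~$\rho^{1 - \theta} \, dg_I / \vol$. By Stokes' theorem,
$$
\int_M P_\eta \, d\nu = c_\nu \sum_I \left( \int_\Sigma dg_I \right) e_{i_1} \wedge \dots \wedge e_{i_m} = c_\nu \, A(\Gamma).
$$
This~$m$-vector is not simple, by~\eqref{nonsimple}.

\smallskip

\emph{Step 4: the integrand.} Choose functions~$\psi_1, \psi_2, \dots$ of class~$\Reg$ with dense span in~$C^3(M)$, the first of which are~$1, z_1, \dots, z_l$. Fix~$k > l$ so large that the conclusions of Proposition~\ref{folprop} hold, and set
$$
N := n + k, \qquad \Psi := (\psi_1, \dots, \psi_k), \qquad K := K_k.
$$
Proposition~\ref{extprop} gives~$\omega$ and an even, uniformly polyconvex integrand~$F \ge \omega$ of class~$\Reg$, with equality exactly on~$K$. Each plane of~$K$ is the image of a linear map~$(\eta(x), D\Psi(x))$, and~$D\Psi(x)$ is injective. Such a plane meets~$\R^n \times \{0\}$ only at the origin. This proves~(a).

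\smallskip

\emph{Step 5: the current.} Fix one of the maps~\eqref{leaf} and define
$$
X : \Sigma \to \R^n \times \R^k, \qquad X := \left( g, \, \rho^\kappa \, \Psi \circ \iota \right).
$$
By~\eqref{pull}, we have~$dX = \rho^\kappa \, \iota^* \zeta^{(k)}$. Hence~$X$ is an immersion of class~$\Reg$, and its oriented tangent plane at~$z$ is~$\tau_k(\iota(z)) \in K$. Moreover,
\begin{equation} \label{jac}
|dX| \le C \rho^{\kappa - 1}, \qquad |\Lambda_m dX| = \rho^{\theta - 1} |P_k \circ \iota| \simeq \rho^{\theta - 1}.
\end{equation}
The map~$X$ extends continuously to~$\overline \Sigma$, with~$X = (g, 0)$ on~$\partial \Sigma$. Its components include~$\rho^\kappa$ and~$\rho^\kappa z$. Therefore the extension is injective, and it is a homeomorphism of~$\overline \Sigma$ onto its image.

Let~$T_*$ be the current of integration over~$X(\Sigma)$. It has finite mass, by~\eqref{jac} and the fact that~$\theta > 0$. To compute its boundary, let~$\Sigma_\varepsilon := \{ \rho > \varepsilon \}$ for small~$\varepsilon > 0$. As~$\varepsilon \to 0$, the currents~$X_\# \cur{\Sigma_\varepsilon}$ converge to~$T_*$ in mass. On~$\partial \Sigma_\varepsilon$ we have~$|X - (g, 0)| \le C \varepsilon^\kappa$. By~\eqref{jac}, the affine homotopy between these two maps shows that
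$$
X_\# \cur{\partial \Sigma_\varepsilon} - (g, 0)_\# \cur{\partial \Sigma_\varepsilon}
$$
is the boundary of a current of mass at most
$$
C \varepsilon^\kappa \varepsilon^{(m - 1)(\kappa - 1)} = C \varepsilon^\theta.
$$
Since~$g_\# \cur{\partial \Sigma_\varepsilon} \to \cur{\Gamma}$, we conclude that~$\partial T_* = \cur{\Gamma}$. Thus~$T_*$ is an integral current, and~(b) and~(c) hold.

It remains to prove~(d). Let~$p = g(z_0)$, with~$z_0 \in \partial \Sigma$. The function~$\rho$ is comparable to the distance from~$\partial \Sigma$, the map~$g$ is Lipschitz, and~$g|_{\partial \Sigma}$ is bi-Lipschitz. Hence~$|g(z) - p| + \rho(z) \simeq |z - z_0|$ on~$\overline \Sigma$. As~$1 \le |\Psi| \le C$ and~$\rho \le C \rho^\kappa$, it follows that
$$
|X(z) - p| \simeq |z - z_0| + \rho(z)^\kappa,
$$
uniformly in~$z$ and~$z_0$. We integrate~\eqref{jac} in collar coordinates and use that~$R^{1 / \kappa} \le R$. For small~$R$ we obtain
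$$
\|T_*\|(B_R(p)) \simeq R^{m - 1} \int_0^{R^{1 / \kappa}} t^{\theta - 1} \, dt \simeq R^{m - 1 + \theta / \kappa} = R^\gamma,
$$
by~\eqref{exps}. The remaining values of~$R \in (0, 1)$ only affect the constants.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}} \label{mainsec}

Let~$F$, $\omega$, $K$ and~$T_*$ be given by Theorem~\ref{calthm}, for any admissible~$\gamma$. Let~$T$ be an integral current with~$\partial T = Q \cur{\Gamma}$. As the constant form~$\omega$ is exact,
$$
\FF(T) \ge T(\omega) = Q \, T_*(\omega) = \FF(Q T_*).
$$
Hence~$Q T_*$ is~$F$-minimizing. Moreover,~$T$ is~$F$-minimizing if and only if
\begin{equation} \label{inK}
\vec T \in K \quad \|T\| \mbox{-almost everywhere}.
\end{equation}

Let~$T$ be a minimizer, and suppose that~$p \in \Gamma$ is a regular boundary point. Let~$V$ be a~$C^1$ submanifold of dimension~$m$ that contains~$\spt T$ near~$p$. Since~$\Gamma \subset \spt T$, we have~$T_p \Gamma \subset T_p V$. Near~$p$, the~$m$-vector~$\vec T$ spans the tangent plane of~$V$ almost everywhere, and every neighbourhood of~$p$ has positive~$\|T\|$-measure. By~\eqref{inK} and the compactness of~$K$, one of the two orientations of~$T_p V$ belongs to~$K$. This contradicts Theorem~\ref{calthm}(a), because~$\{0\} \ne T_p \Gamma \subset \R^n$. Statement~(i) follows.

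Let now~$T_0$ be a blow-up of~$T$ at~$p$. It is a locally integral current with boundary~$Q \cur{T_p \Gamma}$, and so it is not zero. The function~$F - \omega \ge 0$ extends to a convex, positively one-homogeneous function on~$\Lambda_m \R^N$. Its integral against any non-negative continuous weight with compact support is therefore lower semicontinuous along the rescalings of~$T$. Since it vanishes on each of them, we get~$\vec T_0 \in K$ almost everywhere. If~$T_0$ were invariant under the translations along a line of~$T_p \Gamma$, its approximate tangent planes would contain that line. This contradicts Theorem~\ref{calthm}(a) again, and~(ii) is proved. \qed

\section{On the sharpness of the results} \label{optsec}

We first check that, in every dimension, our hypotheses are compatible with Allard's convexity assumption. Write the points of~$\R^{m + 2}$ as~$(z, y, w) \in \C \times \R^{m - 2} \times \C$, and consider the analytic sphere
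$$
\Gamma_0 := \left\{ (z, y, z^2) : |z|^2 + |y|^2 = 1 \right\}.
$$
For~$m = 2$ this is the curve~\eqref{curve}. Integrating over the graph of~$z^2$ on the unit ball~$B$ of~$\R^m$, we find
$$
A(\Gamma_0) = \left( |B| \, e_1 \wedge e_2 + \Big( 4 \int_B |z|^2 \Big) e_{m + 1} \wedge e_{m + 2} \right) \wedge e_3 \wedge \dots \wedge e_m,
$$
which is not simple. Denote by~$x'$ the remaining coordinates of~$\R^N$. Then~$\Gamma_0$ lies on the boundary of the set~$\{ \Phi \le 1 \}$, where
$$
\Phi := |z|^2 + |y|^2 + \frac{1}{9} |w - z^2|^2 + |x'|^2.
$$
This set is diffeomorphic to a closed ball. On it~$|w - z^2| \le 3$, so the Hessian of~$\Phi$ is bounded below by the positive definite form
$$
\frac{2}{3} |dz|^2 + 2 |dy|^2 + \frac{2}{9} |dw - 2 z \, dz|^2 + 2 |dx'|^2.
$$
Hence~$\{ \Phi \le 1 \}$ is a uniformly convex body.

\medskip

Some assumption on~$\Gamma$ is needed in Theorem~\ref{mainthm}, since a flat disc minimizes every elliptic integrand. For Theorem~\ref{calthm}, condition~\eqref{nonsimple} is necessary, and the interval~$(m - 1, m]$ cannot be enlarged.

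\begin{proposition}
Let~$\Gamma \subset \R^n$ be a contour and~$\gamma \in \R$. Suppose that a uniformly polyconvex integrand~$F$, a constant form~$\omega$ and an integral current~$T_*$ satisfy properties~{\rm (a)}, {\rm (b)} and~{\rm (d)} of Theorem~\ref{calthm}. Then~$A(\Gamma)$ is not simple and~$m - 1 < \gamma \le m$.
\end{proposition}

\begin{proof}
Suppose that~$A(\Gamma) = t \sigma$, with~$t \ge 0$ and~$\sigma \in \G$. Integrating~\eqref{supp}, we get
$$
t F(\sigma) + c \int |\vec T_* - \sigma|^2 \, d\|T_*\| \le \FF(T_*) = t \omega(\sigma) \le t F(\sigma).
$$
Thus~$\vec T_* = \sigma$ almost everywhere, and~$\sigma \in K$. If the linear function~$\ell$ vanishes on~$\sigma$, then~$\int_\Gamma d\ell \wedge \alpha = - T_*(d\ell \wedge d\alpha) = 0$ for every smooth~$(m - 2)$-form~$\alpha$ on~$\R^N$. So~$\sigma$ contains the tangent spaces of~$\Gamma$, which contradicts~(a).

If~$\gamma \le m - 1$, the lower bound in~(d) and a packing argument show that all tubular neighbourhoods of~$\Gamma$ have~$\|T_*\|$-measure at least~$c$. This is impossible, as~$\|T_*\|(\Gamma) = 0$.

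Finally, take~$x \in \spt T_* \setminus \Gamma$ at an arbitrarily small distance~$R$ from~$\Gamma$, and let~$p \in \Gamma$ be a nearest point. Since~$T_*$ is~$F$-minimizing, the interior lower density bound~\cite[5.1.6]{F69} gives
$$
\|T_*\|(B_{2 R}(p)) \ge \|T_*\|(B_R(x)) \ge c R^m.
$$
Therefore~$\gamma \le m$.
\end{proof}

In our construction both~$F$ and~$N$ depend on the contour. We do not know the least codimension in which Theorem~\ref{mainthm} holds, and the construction gives no information on integrands close to the area.

\end{document}
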